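# An Ax–Schanuel theorem for Painlevé transcendents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the algebraic relations among the transcendents of all Painlevé equations, for all parameter values outside Picard's case and with arbitrary analytic arguments. Every relation comes from a Bäcklund transformation, composed with folding transformations of degree at most four. We also prove that the Malgrange–Galois groupoid of each of these equations is the full area-preserving groupoid.

## 1. Introduction

Apart from degenerate cases solvable by quadratures, the Painlevé equations are equivalent to the systems $q'=H_p,\ p'=-H_q$ in the following table. The parameters $a=(a_i)$ are complex numbers. The *type* and the integer $\nu$ are explained in §2.

| equation | type | $\nu$ | Hamiltonian |
|---|---|---|---|
| $P_I$ | $\tilde E_8$ | 1 | $H=p^2-q^3-tq$ |
| $P_{II}$ | $\tilde E_7$ | 2 | $H=p^2-(q^2+t)p-a_1q$ |
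| $P_{IV}$ | $\tilde E_6$ | 3 | $H=qp(p-q-t)+a_1p+a_2q$ |
| $P_{III}$ | $\tilde D_8$ | 4 | $tH=q^2p^2+qp-q-t/q$ |
| $P_{III}$ | $\tilde D_7$ | 4 | $tH=q^2p^2+a_1qp+tp+q$ |
| $P_{III}$ | $\tilde D_6$ | 4 | $tH=q^2p^2-(q^2-a_1q-t)p-a_2q$ |
| $P_V$ | $\tilde D_5$ | 4 | $tH=q(q-1)p(p+t)+a_1qp+a_2p+a_3tq$ |
| $P_{VI}$ | $\tilde D_4$ | 4 | $t(t-1)H=q(q-1)(q-t)\big[p^2+(\frac{a_1}{q-t}+\frac{a_2}{q-1}+\frac{a_3}{q})p\big]+a_4(a_1+a_2+a_3-a_4)q$ |

A solution is a *transcendent* if $t,q,p$ are algebraically independent over $\mathbb C$. By the irreducibility theorems of Nishioka, Umemura, Watanabe and others (see [FN] for references), the remaining solutions are the algebraic and the Riccati solutions.

An equation is *Picard* if it is Bäcklund equivalent to Picard's case $(\alpha,\beta,\gamma,\delta)=(0,0,0,\frac12)$ of $P_{VI}$. That case is solved by elliptic functions, and both theorems below fail for it.

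### Previous results

Klimeš [Kl] computed the wild monodromy of $P_V$. He expected it to have an interpretation in Malgrange's Galois groupoid, as the monodromy of $P_{VI}$ does. Behind this expectation are two basic questions.

*What is the Galois groupoid of a Painlevé equation?* It was known to be maximal in these cases:

- $P_I$ (Casale [Ca]);
- non-Picard $P_{VI}$ (Cantat–Loray [CL]);
- $P_{II}$ and $P_{III}$ at certain special parameters (Casale–Weil [CW]);
- every family, for parameters outside an unspecified countable union of proper subvarieties (Casale–Davy [CD]).

*What are the algebraic relations among Painlevé transcendents?* The answer was known in these cases:

- $P_I$ (Nishioka [Ni]);
- parameters algebraically independent over $\mathbb Q$ (Nagloo–Pillay [NP], Nagloo [Na2], Freitag–Nagloo [FN]);
- the family $P_{II}$ with arbitrary parameters (Eagles–Nagloo [EN], November 2026, building on [Na1]).

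In these works all solutions are evaluated at the same $t$. Freitag and Nagloo [FN, §1] ask whether Bäcklund transformations account for all relations, across all families and all non-Picard parameters.

### New results

We answer both questions. We use the geometric definitions of the classical transformations, in terms of Okamoto's surfaces of initial conditions (§2).

- A *Bäcklund transformation* is an isomorphism between Okamoto surfaces. An algebraic change of $t$ is allowed.
- A *folding* is a rational map between Okamoto surfaces that is compatible with the equations and is birationally the quotient by a finite group of automorphisms.

The former are the familiar birational symmetries and rescalings [Sa]. The latter are listed, with formulas, by Tsuda, Okamoto and Sakai [TOS]. The proofs of Theorems A and B use only the definitions, not the lists.

Let $t_1,\dots,t_n$ be nonconstant holomorphic functions on a connected open subset of $\mathbb C^m$, with coordinates $z_j$. Let $(q_i,p_i)$ be a branch of a transcendent, holomorphic on the image of $t_i$. Put
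$$x_i=\big(t_i,\ q_i(t_i),\ p_i(t_i)\big).$$
The equations may have different types and parameters. We call $x_i$ and $x_j$ *classically related* if $t_i,t_j$ are algebraically dependent over $\mathbb C$ and $x_i,x_j$ are the images, under possibly trivial foldings, of two solutions exchanged by a Bäcklund transformation. In that case $\operatorname{trdeg}_{\mathbb C}\mathbb C(x_i,x_j)=3$.

**Theorem A.** *Suppose that none of the equations is Picard and that no two of the $x_i$ are classically related. Then*
$$\operatorname{trdeg}_{\mathbb C}\mathbb C(x_1,\dots,x_n)\ \ge\ 2n+\operatorname{rank}\big(\partial t_i/\partial z_j\big).$$

**Theorem B.** *For every non-Picard equation, the Malgrange–Galois groupoid of $v=\partial_t+H_p\partial_q-H_q\partial_p$ consists of all germs preserving $v$, $dt$ and $dt\wedge dq\wedge dp$.*

In particular this groupoid contains the nonlinear Stokes operators and exponential tori, since these preserve area. Paul and Ramis [PR] conjectured that containment for all Painlevé equations.

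In §3 we attach to each non-Picard equation a canonical *unfolding*. It is another Painlevé equation, which folds onto the given one with degree at most 4. These are the only foldings needed in Theorem A.

**Corollary C.** *Consider non-Picard equations.*

1. *If the $t_i$ are algebraic functions of one variable $z$, then $\operatorname{trdeg}_{\mathbb C(z)}\mathbb C(z,x_1,\dots,x_n)$ is twice the number of classes of classically related $x_i$.*
2. *Two equations have classically related transcendents if and only if their unfoldings have the same type and have parameters in the same orbit of the extended affine Weyl group. In particular, relations between different types occur only among $\tilde D_5,\tilde D_6,\tilde D_8$.*
3. *Let $(q,p)$ be a transcendent. The number of transcendents of the same equation in $\overline{\mathbb C(t,q,p)}$ divides $\nu$.*

So the question of Freitag and Nagloo has a positive answer once foldings are included. In model-theoretic terms, the generic type of every non-Picard Painlevé equation is geometrically trivial and $\omega$-categorical.

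The proof has three steps. The pole of $v$ along the boundary of Okamoto's surface forces correspondences to be unramified away from the Riccati curves, and the complement of those curves has a fundamental group of order at most 4 (§§2–4). A residue formula on the boundary and the $(-1)$-curves of the surface then give Theorem B (§5). Finally, Theorem B reduces all relations to relations between pairs (§6).

## 2. Okamoto surfaces

### Known facts

Let $T\subset\mathbb C$ be the set of nonsingular times. We use the following results of Okamoto [Ok], Sakai [Sa] and Saito–Takebe–Terajima [STT]. See also [KNY], [OKSO] and [ST, Theorem 2.1].

**(F1)** For each type there is a family, defined over $\mathbb Q$, of smooth projective rational surfaces $S=S_{a,t}$ with $t\in T$ and function field $\mathbb C(q,p)$. The form $\omega=dq\wedge dp$ has divisor $-Y$, where $Y=\sum m_iY_i$. The $Y_i$ are $(-2)$-curves forming the affine Dynkin diagram of the given type, and $Y\cdot Y_i=0$. Exactly $\nu$ of the $m_i$ equal $1$. One of the $Y_i$ is the curve $p=\infty$.

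Put $D=\sum Y_i$ and $X=S\setminus D$. For fixed $a$, let $\mathcal X\to T$ be the total space of the surfaces $X$.

**(F2)** The field $v$ is regular on $\mathcal X$. Lifting paths in $T$ along $v$ gives biholomorphisms between fibres; this is the Painlevé property. If $f$ is a local equation of $D$, then $fv$ is regular and tangent to $D$.

**(F3)** Regular functions on $X$ are constant. Conversely, suppose a smooth projective rational surface has an anticanonical divisor of one of the eight types, whose complement has only constant regular functions. Then it is isomorphic to some $S_{a,t}$.

**(F4)** Integration of $\omega$ defines a linear form $\chi$ on $H_2(X,\mathbb Z)=\langle Y_i\rangle^\perp\subset\operatorname{Pic}S$. The value $\chi(Y)$ is nonzero and independent of $(a,t)$. The form $\chi$ depends only on $a$, and $a$ is an affine coordinate on the space of linear forms with this value on $Y$. The isometries of $\langle Y_i\rangle^\perp$ fixing $Y$ form the extended affine Weyl group, whose action on parameters is realized by Bäcklund transformations.

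**(F5)** The $(-2)$-curves in $X$ carry the Riccati solutions [ST]. They form a configuration $4A_1$ exactly in the Picard case (compare [CL]).

### Conventions

Let $k$ be the algebraic closure of a one-variable function field over $\mathbb C$, with a nonzero $\mathbb C$-derivation $\delta$. An *Okamoto surface* is a $k$-surface $S=S_{a,t}$ with $a$ complex and $t\in k\setminus\mathbb C$. Extend $\delta$ to $F=k(S)$ by
$$\delta q=(\delta t)H_p,\qquad \delta p=-(\delta t)H_q.$$
A point of $X$ with values in a differential field over $k$ is *horizontal* if evaluation at it commutes with the derivations. Horizontal points are the solutions, and generic horizontal points are the transcendents. A curve is *invariant* if $\delta$ preserves its ideal.

The field $k$ is abstractly isomorphic to $\mathbb C$. We fix such an isomorphism when we use topology. It turns $S$ into a complex member of the family.

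### The flow near the boundary

For a local equation $f$ of $D$, put $\xi=f\delta$. The restriction of $\xi$ to $D$ is $k$-linear, so it is a vector field on $D$.

**Lemma 2.1.** *The field $\xi|_D$ does not vanish at smooth points of $D$. At a node where $Y_i=\{x=0\}$ meets $Y_j=\{y=0\}$, we have $\xi x=Ax$ and $\xi y=By$ with $A,B$ units, and*
$$m_iA+m_jB=0\quad\text{at the node.}\tag{1}$$

*Proof.* At the node take $f=xy$ and write $\omega=u\,x^{-m_i}y^{-m_j}dx\wedge dy$ with $u$ a unit. By (F2), $A$ and $B$ are regular. The system is Hamiltonian, so $\delta$ preserves $\omega$. This reads
$$\xi u/u-m_iA-m_jB+xA_x+yB_y=0.$$
Since $\xi u$ vanishes at the node, (1) follows.

Suppose $Y_i$ contains $n_i$ nodes. The fields $\xi|_{Y_i}$ define a section of $\Theta_{Y_i}(-\text{nodes})\otimes\mathcal O(D)$, a line bundle of degree $(2-n_i)+(n_i-2)=0$. So this section is either zero or nowhere zero. By (1) and the connectedness of $D$, the same alternative holds on all components. On the component $p=\infty$ the section is nonzero, because $\delta q$ has a pole there. ∎

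The next lemma is an algebraic form of the Painlevé property.

**Lemma 2.2.** *Let $\kappa\supset k$ be a field. Suppose $\delta$ is extended from $k$ to $\kappa((s))$ in the form $\delta_0+g\,s\partial_s$, where $g\in\kappa((s))$ and $\delta_0$ is a derivation preserving $\kappa[[s]]$ with $\delta_0s=0$. Then every horizontal point of $X(\kappa((s)))$ lies in $X(\kappa[[s]])$.*

*Proof.* The point extends to $S(\kappa[[s]])$. Suppose its centre lies on $D$. For a nonzero series $h$ of order $r$,
$$\delta h/h=O(1)+g\,(r+O(s)).\tag{2}$$

Suppose the centre is a node, and let $x,y$ have orders $r,r'>0$. Then $\delta x/x=A/xy$ and $\delta y/y=B/xy$ have poles. By (2), $g$ has a pole and $A/B=r/r'$ at the node. This contradicts (1).

Otherwise choose a local equation $x$ of $D$ and a regular function $y$ such that $\xi y$ is a unit. Let $x$ have order $r>0$. By (F2), $\delta x/x$ has order at least $-r$, so by (2) the same holds for $g$. Then $\delta y=\delta_0y+g\,s\partial_sy$ has order at least $1-r$. But $\delta y=\xi y/x$ has order $-r$, a contradiction. ∎

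### The Riccati curves and their complement

Since $K_S^2=0$, the lattice $\operatorname{Pic}S$ is unimodular of signature $(1,9)$, and $Y^\perp/\mathbb ZY$ is the negative definite lattice $E_8$. We use the following notation.

- $\Delta$ is the union of the complete curves in $X$, and $U=X\setminus\Delta$.
- $N\subset\operatorname{Pic}S$ is spanned by the components of $D\cup\Delta$.
- $\bar N=\mathbb QN\cap\operatorname{Pic}S$.

**Lemma 2.3.**

1. *$\Delta$ is a finite, negative definite configuration of $(-2)$-curves. The components of $D\cup\Delta$ form a basis of $N$.*
2. *$\mathcal O(U)=k$. The group $H_1(U,\mathbb Z)$ has order $[\bar N:N]$. The form $\omega$ is not exact on $U$. There is no nonzero regular $1$-form or vector field on $U$.*
3. *Every invariant curve in $X$ lies in $\Delta$. The constants of $F$ are $\mathbb C$.*

*Parts 1 and 2 hold for any member of the family over $k$.*

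*Proof.* (1) Let $Z\ne0$ be an effective divisor on $S$ disjoint from $D$. Then $Z^2\le0$. Equality would give $Z\sim mY$, hence a nonconstant regular function on $X$. So $Z^2<0$. If $Z_+,Z_-$ are effective without common components, then $(Z_+-Z_-)^2\le Z_+^2+Z_-^2$. This gives negative definiteness, and therefore finiteness and independence. Adjunction shows that the curves are $(-2)$-curves.

(2) The curve $\Delta$ contracts to normal points, so $\mathcal O(U)=\mathcal O(X)=k$. The group $H_1(U,\mathbb Z)$ is the cokernel of $H_2(S,\mathbb Z)\to\operatorname{Hom}(N,\mathbb Z)$. By unimodularity its order is $[\bar N:N]$.

The kernel of $H^2(X,\mathbb C)\to H^2(U,\mathbb C)$ is spanned by the components of $\Delta$, and $\omega$ has zero integral on each of them. By negative definiteness, if $\omega$ were exact on $U$ it would be exact on $X$. This contradicts (F4).

For the last claim we argue as in [STT, Proposition 2.1]. A regular $1$-form $\eta$ on $U$ has $d\eta=c\omega$ with $c\in k$, so $c=0$. Since $H^1(U,\mathbb C)=0$, the algebraic de Rham theorem shows that $\eta$ is the differential of a regular function. Hence $\eta=0$. Vector fields correspond to $1$-forms through $\omega$.

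(3) Let $C$ be an irreducible invariant curve. Its generic point is horizontal. At any place of $k(C)$, with uniformizer $s$, the induced derivation is $\delta_0+(\delta s)\partial_s$, where $\delta_0$ acts on coefficients. By Lemma 2.2 every place is centred in $X$, so $C$ is complete. A constant of $F$ outside $k$ would have infinitely many invariant level curves. ∎

By part 3, $v$ has no nonconstant rational first integral. Hence the leaf through a very general point of $\mathcal X$ is Zariski dense [Bo].

## 3. Unfolding

In this section $S$ is not Picard. Let $R\subset E_8$ be the image of $\langle Y_i\rangle$. It is the finite root lattice of the given type, and $|R^*/R|=\nu$. Its orthogonal complement is as follows.

| $R$ | $D_4$ | $D_5$ | $D_6$ | $D_7$ | $D_8$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|---|---|
| $R^\perp$ | $D_4$ | $A_3$ | $2A_1$ | $\langle-4\rangle$ | $0$ | $A_2$ | $A_1$ | $0$ |

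The components of $\Delta$ span a root sublattice of $R^\perp$, which we also call $\Delta$. Among sublattices of these $R^\perp$ that are spanned by roots, only $4A_1\subset D_4$ is not primitive. So by (F5), $\Delta$ is primitive.

**Lemma 3.1.** *The index $[\bar N:N]$ divides $\nu$. There is a $(-1)$-curve $E$ disjoint from $\Delta$. For every $\beta\in N^\perp$, some class in $E+\beta+\mathbb ZY$ contains a $(-1)$-curve.*

*Proof.* Orthogonal projection gives a homomorphism $\bar N/N\to R^*/R$. It is injective because $\Delta$ is primitive. This proves the first claim.

For each component $Y_i$ of multiplicity one, let $d_i:\bar N\to\mathbb Q$ be the coefficient of $Y_i$. Fix one such component $Y_0$. The differences $d_i-d_0$ vanish on $Y$ and on $\Delta$. As linear forms on $R$, they are zero and the minuscule fundamental weights. They therefore give all characters $R^*/R\to\mathbb Q/\mathbb Z$.

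The character $-d_0$ of $\bar N/N$ extends to $R^*/R$. So it equals some $d_i-d_0$, which means that $d_i$ is integral on $\bar N$. Renumber so that $i=0$. By unimodularity there is a class $L$ with $L\cdot Y_0=1$ that is orthogonal to all other components of $D\cup\Delta$.

For any such $L$, the number $L^2\equiv L\cdot K_S\pmod 2$ is odd. Adding a multiple of $Y$, we arrange $L^2=-1$. Then $\chi(\mathcal O(L))=1$. Also $K_S-L$ is not effective, since it has negative degree on the nef class $Y$. So $L$ is effective.

Since $L\cdot Y=1$, we can write $L=E+Z$, where $E$ is an irreducible curve with $E\cdot Y=1$ and $Z\ge0$ is supported on $D\cup\Delta$. Adjunction gives
$$-1\le E^2=-1-2L\cdot Z+Z^2 .$$
Here $L\cdot Z\ge0$ and $Z^2\le0$, so both vanish. Thus $Z$ is a multiple of $Y$, and then $Z=0$. So $L=E$ is a $(-1)$-curve. The same argument applies to $L+\beta$. ∎

**Proposition 3.2.** *The group $\pi_1(U)$ is abelian of order $[\bar N:N]$.*

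*Proof.* The curve $E$ meets $D$ transversally at one point of $Y_0$, and $E\setminus D\cong\mathbb A^1$ lies in $U$. So a meridian of $Y_0$ is trivial in $\pi_1(U)$.

Contract $E$. The resulting surface $\Sigma$ has $-K_\Sigma$ nef and $K_\Sigma^2=1$. By [De], $|-K_\Sigma|$ is a pencil with a single base point $o$. Every member is smooth at $o$, and the general member $C$ is an elliptic curve.

The image of $Y$ is a member of the pencil. The point $o$ lies on the image of $Y_0$, its only component of positive degree. The components of $\Delta$ lie in other members and avoid $o$.

The pencil therefore defines a morphism $U\setminus E\to\mathbb A^1$ with general fibre $C\setminus o$, and every fibre has a smooth point. By [No, Lemma 1.5], $\pi_1(C\setminus o)$ surjects onto $\pi_1(U\setminus E)$, hence onto $\pi_1(U)$. The commutator of its two standard generators is a loop around $o$, which is a meridian of $Y_0$. So $\pi_1(U)$ is abelian. Lemma 2.3 gives its order. ∎

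Call $S$ *unfolded* if $U$ is simply connected. This forces $\bar N=N$, so a Picard surface is never unfolded.

**Proposition 3.3.** *The function field of the universal cover of $U$ is, as a differential field over $k$, the function field of an unfolded Okamoto surface $\hat S$. The pairs $(S,Y)$ and $(\hat S,\hat Y)$ have the same log canonical threshold.*

We call $\hat S$ the *unfolding* of $S$.

*Proof.* **The surface.** Contract $\Delta$ to obtain $S_0$. Normalize $S_0$ in the function field of the universal cover $U'$. Over $S_0\setminus D$ the result is étale in codimension one, so it has only Du Val singularities there. Let $g:W\to S_0$ be obtained by minimally resolving the normalization, and put $\hat X=W\setminus g^{-1}(D)$.

Then $\hat X\setminus U'$ consists of finitely many points and $(-2)$-curves. These are the only complete curves in $\hat X$. The surface $\hat X$ is simply connected, $\mathcal O(\hat X)=k$, and $\omega'=g^*\omega$ has no zeros or poles on $\hat X$.

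The divisor $g^*Y$ has support $W\setminus\hat X$ and is orthogonal to each of its components. Contract $(-1)$-curves in this support until none remain, obtaining $\pi:W\to\hat S$. Then $g^*Y=\pi^*Z$, where $Z$ has the same two properties on $\hat S$.

The canonical divisor $K=\operatorname{div}\omega'$ of $\hat S$ is supported on $Z$. So $K\cdot Z_b=0$ for each connected part $Z_b$ of $Z$. If $Z_b$ is reducible, its components have negative square and are not $(-1)$-curves, so $K$ has nonnegative degree on each. In all cases, therefore, $K$ is orthogonal to every component of $Z$.

By Zariski's lemma, $K=-\sum c_bZ_b$ with $c_b$ rational. Each connected part of $g^{-1}(D)$ contains a curve dominating some $Y_i$, and $\omega'$ has a pole along that curve. Hence $c_b>0$, and $\hat Y=-K$ is effective.

The surface $\hat S$ is simply connected and its plurigenera vanish, so it is rational. Since $H^1(\hat S,K)=0$, the divisor $\hat Y$ is connected. Since $K^2=0$, the surface contains a $(-1)$-curve, so $\hat Y$ is primitive. Thus $\hat Y$ is one of Kodaira's configurations, and $Z=c\hat Y$ for a positive integer $c$.

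The line $E\setminus D$ lifts to $U'$, and the closure of a lift has degree one on $g^*Y$. Hence $c=1$ and
$$g^*Y=\pi^*\hat Y.\tag{3}$$

**The type.** Taking the infimum over divisorial valuations $w$ centred on $D$, we have
$$\operatorname{lct}(S,Y)-1=\inf_w\frac{\operatorname{ord}_w\omega+1}{w(Y)}.$$
When $w$ is extended to $k(\hat S)$, the numerator is multiplied by the ramification index. By (3), so is the denominator. The two thresholds therefore agree.

The threshold is $\frac12$ for $\tilde D_n$, and $\frac13,\frac14,\frac16$ for $\tilde E_6,\tilde E_7,\tilde E_8$. It exceeds $\frac12$ for all other Kodaira configurations. So $\hat Y$ has one of our eight types. By (F3), $\hat S\cong S_{\hat a,\hat t}$, with $\hat a$ and $\hat t$ defined over $k$.

**The derivation.** Spread the construction out over a complex curve, and shrink the curve so that the families are topologically locally trivial. The closed form $dq\wedge dp+dH\wedge dt$ is regular on $\mathcal X$, because it restricts to $\omega$ on the fibres and is annihilated by $v$. Its pullback shows that the periods of $\omega'$ on cycles in $U'$ are locally constant. The periods on the $(-2)$-curves vanish. Together these cycles span $H_2(\hat X,\mathbb Q)$.

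The form $\omega'$ is a multiple of the standard form of $S_{\hat a,\hat t}$. By (F4), the period on $\hat Y$ shows that the multiplier is constant. The other periods then show that $\hat a$ is constant.

If $\hat t\notin\mathbb C$, then $\hat X$ carries its Painlevé derivation. If $\hat t\in\mathbb C$, it carries the extension of $\delta|_k$ that kills $\hat q$ and $\hat p$. In either case this derivation differs from the lift of $\delta$ by a regular vector field on $U'$. That field extends over the finitely many missing points and vanishes by Lemma 2.3(2). The second case is impossible, because a finite extension of $F$ has constants $\mathbb C$. ∎

### The list of unfoldings

The degree $d=[\bar N:N]$ satisfies
$$d^2=\big|\det R\cdot\det\Delta\,/\det(\Delta^\perp\cap R^\perp)\big|.$$
The orbifold Euler number $e$ of $S_0\setminus D$ is multiplied by $d$ under unfolding. It equals $10-\operatorname{rank}R$, minus $\frac32,\frac83,\frac{15}4,\frac{39}8$ for each connected part of $\Delta$ of type $A_1,A_2,A_3,D_4$ respectively.

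The unfolded cases are:

- $\tilde D_4$ with $\Delta=\emptyset,A_1,A_2$, where $e=6,\frac92,\frac{10}3$;
- $\tilde D_5$ with $\Delta=\emptyset,A_1,A_2$, where $e=5,\frac72,\frac73$;
- $\tilde D_6$ and $\tilde D_7$ with $\Delta=\emptyset$, where $e=4,3$;
- $\tilde E_6$ with $\Delta=\emptyset,A_1$, where $e=4,\frac52$;
- $\tilde E_7$ and $\tilde E_8$ with $\Delta=\emptyset$, where $e=3,2$.

The threshold and $e$ distinguish these cases. This determines the unfolding in all the others.

| type, $\Delta$ | $e$ | $d$ | unfolding |
|---|---|---|---|
| $\tilde D_4,\ 2A_1$ | $3$ | 2 | $\tilde D_4,\ \emptyset$ |
| $\tilde D_4,\ 3A_1$ | $3/2$ | 4 | $\tilde D_4,\ \emptyset$ |
| $\tilde D_4,\ A_3$ | $9/4$ | 2 | $\tilde D_4,\ A_1$ |
| $\tilde D_4,\ D_4$ | $9/8$ | 4 | $\tilde D_4,\ A_1$ |
| $\tilde D_5,\ 2A_1$ | $2$ | 2 | $\tilde D_6,\ \emptyset$ |
| $\tilde D_5,\ A_3$ | $5/4$ | 4 | $\tilde D_5,\ \emptyset$ |
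| $\tilde D_6,\ A_1$ | $5/2$ | 2 | $\tilde D_5,\ \emptyset$ |
| $\tilde D_6,\ 2A_1$ | $1$ | 4 | $\tilde D_6,\ \emptyset$ |
| $\tilde D_8,\ \emptyset$ | $2$ | 2 | $\tilde D_6,\ \emptyset$ |
| $\tilde E_6,\ A_2$ | $4/3$ | 3 | $\tilde E_6,\ \emptyset$ |
| $\tilde E_7,\ A_1$ | $3/2$ | 2 | $\tilde E_7,\ \emptyset$ |

## 4. Correspondences

The following lemma is a geometric version of the rationality arguments in [Ni] and [Na1].

**Lemma 4.1.** *Let $S$ be unfolded. Let $P\in Z(\bar F)$ be a horizontal point, where either*

- *$Z=X'$ for an Okamoto surface $S'$, or*
- *$Z=\mathbb P(\Omega^1_{X/k})$ with its induced derivation, and $P$ lies over the generic point of $X$.*

*Then $P\in Z(F)$, and the resulting rational map $X\dashrightarrow Z$ is defined at the generic point of every curve in $X$.*

*Proof.* Let $C\subset X$ be an irreducible curve with local equation $x$. Consider a valuation of $F(P)$ above $C$. It gives an embedding $F(P)\subset\kappa((s))$, where $s^e=x$ and $\kappa$ is finite over $k(C)$.

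Since $\delta$ is regular along $C$, it preserves $\kappa[[x]]$. So $\delta_0=\delta-(\delta x)\partial_x$ kills $s$ and preserves $\kappa[[s]]$. Therefore $P\in Z(\kappa[[s]])$, by Lemma 2.2 in the first case and by properness in the second.

Now suppose $C\not\subset\Delta$. By Lemma 2.3(3), $\delta x$ is a unit. Each summand of
$$\kappa((s))=\bigoplus_{j=0}^{e-1}s^j\kappa((x))$$
is stable under $\delta$. On the summands with $j\ne0$, $\delta$ lowers the order of every nonzero element by exactly $e$.

Let $h$ be a function on $Z$ that is regular at the centre of $P$. All the derivatives $\delta^rh(P)$ lie in $\kappa[[s]]$, because $\delta$ is regular on $Z$. So $h(P)$ has no component with $j\ne0$. Thus $F(P)\subset\kappa((x))$, and the valuation is unramified.

By purity of the branch locus, $F(P)$ defines an étale cover of $U$. Since $U$ is simply connected, $F(P)=F$. ∎

**Proposition 4.2.** *Let $S,S'$ be unfolded. Let $P,P'$ be generic horizontal points of $S,S'$ with $\overline{k(P)}=\overline{k(P')}$. Then $P'=\Phi(P)$ for an isomorphism $\Phi:S\to S'$. Conversely, every isomorphism of Okamoto surfaces commutes with $\delta$.*

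*Proof.* Lemma 4.1, applied in both directions, gives a birational map $\Phi$ with $P'=\Phi(P)$. It also shows that $\Phi$ sends no curve of $X$ into $D'$, and likewise for $\Phi^{-1}$. So $\Phi^*\omega'$ is regular on $X$, and it equals $c\omega$ with $c\in k^*$.

Resolve $\Phi$ by birational morphisms $\pi:W\to S$ and $\pi':W\to S'$. A curve contracted by $\pi$ to a point of $X$ is a zero of $\pi^*\omega$. Since $\omega'$ has no zeros on $S'$, the curve is also contracted by $\pi'$. Hence $\Phi$ is a morphism on $X$. The preimage of $D'$ in $X$ has pure codimension one, so it is empty. By symmetry $\Phi$ restricts to an isomorphism $X\cong X'$.

Thus $\pi^*Y$ and $\pi'^*Y'$ have the same connected support. Each is orthogonal to all components of that support and has a coefficient equal to $1$. By Zariski's lemma they are equal. Comparing the two expressions for $\operatorname{div}\pi^*\omega$ gives $K_{W/S}=K_{W/S'}$. So $\pi$ and $\pi'$ contract the same curves, and $\Phi$ is an isomorphism.

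Conversely, (F3) gives $|-K_S|=\{Y\}$. So any isomorphism maps $U$ onto the corresponding open set of $S'$. The two derivations then differ by a regular vector field on $U$, which is zero. ∎

In particular, the deck group $G=\pi_1(U)$ of a non-Picard surface acts on $\hat S$ by automorphisms. So $\hat S\dashrightarrow S$ is a folding.

**Proposition 4.3.** *The order of $\operatorname{Aut}(S)$ divides $\nu$.*

*Proof.* An automorphism fixes $Y$ and multiplies $\omega$ by a scalar. The scalar is $1$ because $\chi(Y)\ne0$. So automorphisms preserve $\omega$ and $\chi$.

We first show that the group is finite. A subgroup of finite index fixes every $Y_i$ and acts trivially on $Y^\perp/\mathbb ZY$. Let $g$ lie in this subgroup and let $\beta\in\langle Y_i\rangle^\perp$. Then $g\beta-\beta$ is a multiple of $Y$ with period zero, so it vanishes.

Hence $g$ is the identity on $Y^\perp$. An isometry of $\operatorname{Pic}S$ with this property is the identity. The subgroup thus fixes an ample class and is an algebraic group of finite type. Its Lie algebra vanishes by Lemma 2.3(2). So $\operatorname{Aut}(S)$ is finite.

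Now suppose $g$ preserves a component $Y_0$ of multiplicity one. This component contains one node, whose complement is $\mathbb A^1$. The residue of $\omega$ is a nowhere vanishing $1$-form on this line. So $g$ acts on the line by a translation of finite order, that is, trivially.

By Lemma 2.1, the polar part of $\delta$ identifies the conormal and tangent lines at a general point of $Y_0$. Since $g$ commutes with $\delta$, it acts trivially on both lines. Having finite order, $g$ is the identity. So $\operatorname{Aut}(S)$ acts freely on the $\nu$ components of multiplicity one. ∎

## 5. The Galois groupoid

Let $\mathbf G_r$ be the group of $r$-jets of area-preserving germs of $(\mathbb C^2,0)$. Let $\mathcal R_r\to\mathcal X$ be the principal $\mathbf G_r$-bundle of $r$-jets of area-preserving germs from $(\mathbb C^2,0)$ to the fibres of $\mathcal X\to T$. The field $v$ lifts to $\mathcal R_r$. This lift is the $r$-th variational equation.

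Let $\mathrm{Gal}_r\subset\mathbf G_r$ be its Picard–Vessiot group over $\bar F$, a field whose constants are $\mathbb C$. This group is connected, and $\mathrm{Gal}_{r+1}$ surjects onto $\mathrm{Gal}_r$. Invariant $\bar F$-subvarieties of an associated bundle correspond to $\mathrm{Gal}_r$-stable subvarieties of its standard fibre.

**Theorem 5.1.** *For a non-Picard equation, $\mathrm{Gal}_r=\mathbf G_r$ for all $r$. Hence no proper invariant closed subvariety of $\mathcal R_r$ dominates $\mathcal X$.*

As in [Ca] and [CL], the task is to exclude invariant line fields and invariant affine structures. The use of variational equations follows [CW].

*Proof.* Unfolding does not change $\bar F$, and it changes $\omega$ only by a constant. So we may assume that $S$ is unfolded. Then $\bar N=N$.

**Step 1: $\mathrm{Gal}_1=\mathrm{SL}_2$.** Otherwise $\mathrm{Gal}_1$ lies in a Borel subgroup, and $\mathbb P(\Omega^1_{X/k})$ has a horizontal $\bar F$-point over the generic point of $X$. By Lemma 4.1 it is defined over $F$. So there is a nonzero $\eta\in\Omega^1_{F/\mathbb C}$ with
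$$\eta(\delta)=0,\qquad \iota_\delta d\eta\in F\eta.$$

The sheaf $\Omega^1_{S/\mathbb C}$ is locally free of rank three. Its saturated subsheaf $M=F\eta\cap\Omega^1_{S/\mathbb C}$ is a line bundle. The map $M\to\Omega^1_{S/k}$ is nonzero, because $\eta(\delta)=0$. It defines a foliation $\mathcal G$ of $S$.

We claim that $M\cdot Y=0$. The operator $\nabla_\xi\mu=\iota_\xi d\mu$ preserves $M$. It is $\mathcal O$-linear in $\xi$ and satisfies the Leibniz rule. By Lemma 2.1 it induces a connection on each $M|_{Y_i}$, with at most simple poles at the nodes and no other poles.

At a node $Y_i\cap Y_j$, let $\lambda$ be the scalar by which $\nabla_\xi$ acts on the fibre of $M$. The residues on $Y_i$ and $Y_j$ are $\lambda/B$ and $\lambda/A$. The residue theorem and (1) give
$$M\cdot Y=-\sum_{\text{nodes}}\lambda\Big(\frac{m_i}{B}+\frac{m_j}{A}\Big)=0 .$$

Only finitely many $(-1)$-curves are tangent to $\mathcal G$. Indeed, by Jouanolou's theorem [Jo], either $\mathcal G$ has finitely many algebraic leaves or it is given by a pencil, and the members of a pencil contain only finitely many negative curves. So for all but finitely many $(-1)$-curves $E'$, the map $M|_{E'}\to\Omega^1_{E'}$ is nonzero, and $M\cdot E'\le-2$.

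Let $\beta\in N^\perp\setminus\mathbb ZY$. Lemma 3.1 gives distinct $(-1)$-curves $E_j\in E+j\beta+\mathbb ZY$ for $j\in\mathbb Z$. The numbers
$$M\cdot E_j=M\cdot E+j\,M\cdot\beta$$
are bounded above, so $M\cdot\beta=0$. Hence $M\in(N^\perp)^\perp=N$, and $M|_U$ is trivial. This produces a nonzero regular $1$-form on $U$, contrary to Lemma 2.3(2).

**Step 2: $\mathrm{Gal}_2=\mathbf G_2$.** Write $\mathrm{Sym}^j$ for the space of binary forms of degree $j$. The kernel of $\mathbf G_2\to\mathrm{SL}_2$ is the irreducible module $\mathrm{Sym}^3$. So if $\mathrm{Gal}_2\ne\mathbf G_2$, then $\mathrm{Gal}_2$ is a Levi subgroup, conjugate to $\mathrm{SL}_2$.

In that case $\mathcal R_2/\mathrm{SL}_2$ has a horizontal $\bar F$-point. This is an invariant torsion-free connection $\nabla$ on $\Theta_{X/k}$ that preserves $\omega$. Two such connections differ by an invariant tensor of type $\mathrm{Sym}^3$, which vanishes by Step 1. So $\nabla$ is unique, and hence defined over $F$. Its curvature is an invariant tensor of type $\mathrm{Sym}^2$, so $\nabla$ is flat.

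In local coordinates on $X$, invariance says that the vector $\Gamma$ of Christoffel symbols satisfies $\delta\Gamma=\mathsf A\Gamma+\mathsf B$, with $\mathsf A$ and $\mathsf B$ regular. Along a non-invariant curve, $\delta$ raises the order of any pole. So by Lemma 2.3(3), $\nabla$ is regular on $U$.

Since $U$ is simply connected, it has a global parallel holomorphic coframe. These forms are closed because $\nabla$ is torsion-free. Hence $\omega=dh_1\wedge dh_2$ for holomorphic functions $h_1,h_2$ on $U$. This contradicts Lemma 2.3(2).

**Step 3: all $r$.** The unipotent radical of $\mathbf G_r$ has Lie algebra $\mathfrak n=\bigoplus_{j=3}^{r+1}\mathrm{Sym}^j$, with the truncated Poisson bracket. We have $\{\mathrm{Sym}^3,\mathrm{Sym}^j\}=\mathrm{Sym}^{j+1}$, since the left side is a nonzero submodule of an irreducible module. So $\mathfrak n/[\mathfrak n,\mathfrak n]=\mathrm{Sym}^3$.

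By Step 2, $\mathfrak n\cap\operatorname{Lie}\mathrm{Gal}_r$ surjects onto this quotient. Since $\mathfrak n$ is nilpotent, $\mathfrak n\subset\operatorname{Lie}\mathrm{Gal}_r$. With Step 1 this gives $\mathrm{Gal}_r=\mathbf G_r$. ∎

*Proof of Theorem B.* The Galois groupoid is the Zariski closure of the jets of the flow of $v$ (see [CD]). A germ preserving $v$, $dt$ and the volume form is determined by an arbitrary area-preserving germ between two fibres. So the $r$-jets of such germs form $(\mathcal R_r\times\mathcal R_r)/\mathbf G_r$.

By Theorem 5.1, a leaf in $\mathcal R_r$ lying above a Zariski dense leaf is Zariski dense. Pairs of points on it represent jets of the flow, and these pairs are Zariski dense in $\mathcal R_r\times\mathcal R_r$. ∎

## 6. Proof of Theorem A

The idea of deriving an Ax–Schanuel theorem from a large differential Galois group comes from [BCFN], where the group is finite dimensional. Here we use the infinite dimension directly. A relation that does not come from a pair would give an invariant finite-dimensional family of curves in the space of leaves, and there is no such family.

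**Lemma 6.1.** *Let $(\mathcal X,v)$ be non-Picard, and let $\phi:W\dashrightarrow\mathcal X$ be a dominant rational map from an irreducible complex variety. Let $\partial,\theta$ be rational vector fields on $W$ such that $\phi_*\partial=v$ and $\phi_*\theta$ is generically not proportional to $v$. For general $w\in W$, project the $\theta$-orbit of $w$ to the local leaf space of $v$, obtaining a germ of a smooth curve $c_w$. Then $c_w$ cannot be locally constant along the general orbit of $\partial$.*

*Proof.* Let $J_r\to\mathcal X$ be the bundle of $r$-jets of smooth unparametrized curves in the fibres of $\mathcal X\to T$. It has dimension $3+r$. It is associated with $\mathcal R_r$, and $\mathbf G_r$ acts transitively on its standard fibre. By Theorem 5.1, no proper invariant subvariety of $J_r$ dominates $\mathcal X$.

Put $w_s=\exp(s\theta)w$. In the fibre through $\phi(w)$, the curve $c_w$ is
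$$s\longmapsto\exp\big((t(w)-t(w_s))\,v\big)\,\phi(w_s).$$
Its Taylor coefficients are rational in $w$. So its $r$-jet defines a rational map $W\dashrightarrow J_r$.

If $c_w$ is constant along $\partial$, this map carries $\partial$ to the lift of $v$. The closure of its image is then invariant and dominates $\mathcal X$. Hence $\dim W\ge3+r$ for every $r$, which is absurd. ∎

Let $(\mathcal X_i,v_i)$ be non-Picard equations. Let $V\subset\prod_{i=1}^n\mathcal X_i$ be an irreducible subvariety that dominates each factor. Let $\mathcal N_i\subset\Omega^1_{\mathbb C(V)/\mathbb C}$ be the two-dimensional space spanned by the pullbacks of the $1$-forms on $\mathcal X_i$ that annihilate $v_i$.

**Proposition 6.2.** *Suppose that no $dt_i$ lies in $\sum_j\mathcal N_j$. If this sum is not direct, then $\mathcal N_i=\mathcal N_j$ for some $i\ne j$.*

*Proof.* Replacing $V$ by a projection, we may assume that the sum of any $n-1$ of the $\mathcal N_i$ is direct. By hypothesis there is a rational vector field $\partial$ on $V$ that is annihilated by all the $\mathcal N_j$ and has $\partial t_1=1$. It projects to $v_1$.

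Near a general point of $V$, let $Q_i\subset\mathbb C^2$ be a local leaf space of $v_i$. The natural map $\rho:V\to\prod Q_i$ is a submersion onto a submanifold $Q$ of dimension $\dim\sum\mathcal N_j$. It is constant along $\partial$. The projection of $Q$ to the product of any $n-1$ factors is a submersion. So $\dim Q$ is $2n-1$ or $2n-2$.

*Case 1: $\dim Q=2n-1$.* Choose a rational vector field $\theta$ annihilated by $\mathcal N_2,\dots,\mathcal N_n$ but not by $\mathcal N_1$. The fibre of $Q\to Q_2\times\dots\times Q_n$ through $\rho(w)$ is a curve, and $c_w$ is its projection to $Q_1$. So $c_w$ depends only on $\rho(w)$. This contradicts Lemma 6.1.

*Case 2: $\dim Q=2n-2$ and $n\ge3$.* Now the projection of $Q$ to any $n-1$ factors is a local isomorphism. Fix a point of $Q$ and a nonzero tangent vector $\zeta$ to $Q_3$. There are unique tangent vectors to $Q$ of the forms
$$(\eta,0,\zeta,0,\dots,0)\qquad\text{and}\qquad(\eta,\eta',0,\dots,0),\tag{4}$$
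with the same $\eta$, and $\eta\ne0$.

Let $W$ be the total space, over an open subset of $V$, of the pullback of the normal bundle $\Theta_{\mathcal X_3}/\langle v_3\rangle$. Coordinates on $Q_3$ identify $W$ locally with $V\times\mathbb C^2$, whose points we write as $(w,\zeta)$. A tangent vector to $V$ annihilated by $\mathcal N_3$ lifts to $W$ by the linearized flow of $v_3$. This lifting is algebraic, and it keeps $\zeta$ constant. Lift $\partial$ in this way.

The second vector in (4) is obtained by linear algebra from the $\mathcal N_i$. So it depends rationally on $(w,\zeta)$, as an element of $\Theta_V/\ker d\rho$. Lift it to $\Theta_V$ by a rational splitting, and then lift it to $W$. This gives a rational vector field $\theta$ on $W$.

The $\theta$-orbit of $(w,\zeta)$ projects to the orbit of $\rho(w)$ under a vector field on $Q$ that depends only on $\zeta$. So the curve $c_{(w,\zeta)}\subset Q_1$ depends only on $(\rho(w),\zeta)$, which is constant along $\partial$. This again contradicts Lemma 6.1.

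The only remaining case is $n=2$ and $\dim Q=2$. This means $\mathcal N_1=\mathcal N_2$. ∎

It remains to show that a correspondence between two Painlevé foliations respects the time variables.

**Proposition 6.3.** *If $V\subset\mathcal X_1\times\mathcal X_2$ satisfies $\mathcal N_1=\mathcal N_2$, then $\dim V=3$ and $t_2$ is algebraic over $\mathbb C(t_1)$.*

*Proof.* The general fibres of $V\to\mathcal X_1$ are tangent to $v_2$. If they had positive dimension, the general leaf of $v_2$ would be algebraic. So $\dim V=3$, and the two foliations agree on $V$.

Put $f=t_2$ if the second equation has type $\tilde E_n$, and $f=1/t_2$ if it has type $\tilde D_n$. Suppose $f\notin k=\overline{\mathbb C(t_1)}$. Then some coefficient of the minimal polynomial of $f$ over $\mathbb C(\mathcal X_1)$ lies outside $k$. By Lemma 2.3, this coefficient has a pole along a non-invariant divisor of $\mathcal X_1$.

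Replace $V$ by the normalization of $\mathcal X_1$ in $\mathbb C(V)$. Then $f$ has a pole along a divisor lying above that non-invariant divisor. Near a general point of it there are analytic coordinates $(c_1,c_2,s)$ such that $c_1,c_2$ are first integrals and $1/f=s^m$ for some $m\ge1$. The functions $q_2,p_2$ are meromorphic in these coordinates, and $V$ dominates $\mathcal X_2$. So an open set of solutions of the second equation are meromorphic in $(1/f)^{1/m}$ at $1/f=0$. We show that this is impossible.

*Type $\tilde E_n$.* All solutions are meromorphic on $\mathbb C$. The solutions just found are also meromorphic at infinity, so they are rational. This contradicts the Zariski density of very general leaves.

*Type $\tilde D_n$.* The $m$-th power of the monodromy around $t=0$ is the identity on an open set. By (F2) it is therefore the identity on the whole fibre. Put $t=\varepsilon e^\tau$ with $\varepsilon$ small. Then every solution returns to its initial value when $\tau$ increases by $2\pi im$.

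As $\varepsilon\to0$, the system in $\tau$ tends to the autonomous system with Hamiltonian $h=(tH)|_{t=0}$. Put $u=qp$. In each of the five cases, the table in §1 gives
$$h=u^2+bu+\sigma\,B(u),$$
where $b$ is a constant, $\sigma$ is $q$ or $p$, and $B$ is a nonzero polynomial. Along the autonomous flow, $h$ is constant and
$$du/d\tau=\pm(u^2+bu-h).$$
For a general solution, $u$ is meromorphic on $\mathbb C$, and hence so are $q$ and $p$. The periods of $u$ are the integer multiples of $2\pi i/\sqrt{b^2+4h}$. For general $h$ they do not include $2\pi im$.

Choose a segment $[\tau_0,\tau_0+2\pi im]$ on which this solution is regular and whose endpoints give different values of $u$. By continuity in $\varepsilon$, the nearby solutions of the true equation do not return to their initial values either. This is a contradiction. ∎

*Proof of Theorem A.* Let $V\subset\prod\mathcal X_i$ be the Zariski closure of the image of $(x_1,\dots,x_n)$. It dominates each factor, because the solutions are transcendents and the $t_i$ are nonconstant.

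Pull rational $1$-forms on $V$ back to the domain in $\mathbb C^m$. This kills every $\mathcal N_j$ but no $dt_i$. So the hypothesis of Proposition 6.2 holds, and
$$\dim V\ \ge\ \dim\sum_j\mathcal N_j+\operatorname{rank}(\partial t_i/\partial z_j).$$
If the sum is direct, this is the desired inequality.

Otherwise $\mathcal N_i=\mathcal N_j$ for some $i\ne j$. Apply Proposition 6.3 to the projection of $V$ to $\mathcal X_i\times\mathcal X_j$. It shows that $t_i$ and $t_j$ generate the same algebraically closed field $k$ over $\mathbb C$, and that $\overline{k(x_i)}=\overline{k(x_j)}$. Both points are horizontal for the derivation $\delta=v_i$ of this field.

Lift $x_i$ and $x_j$ to the unfoldings given by Proposition 3.3. By Proposition 4.2 the lifts correspond under an isomorphism. So $x_i$ and $x_j$ are classically related, contrary to hypothesis. ∎

*Proof of Corollary C.* (1) By Propositions 3.3 and 4.2, two of the $x_i$ are classically related exactly when they are interalgebraic over $\overline{\mathbb C(z)}$. So this is an equivalence relation. Apply Theorem A to a set of representatives.

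(2) Related transcendents give an isomorphism between the unfoldings. Specialize it at a general complex time. It induces an isometry of the lattices $\langle Y_i\rangle^\perp$ that fixes $Y$. It multiplies $\omega$ by a scalar, which is $1$ by (F4). So the parameters lie in one orbit. The converse is the last statement of (F4). The claim about types follows from the table in §3.

(3) Fix a lift $\hat P\in\hat S$ of the given transcendent. By Proposition 4.2, the transcendents in question are exactly the images in $S$ of the points $g\hat P$ with $g\in\operatorname{Aut}(\hat S)$. Their number is $[\operatorname{Aut}(\hat S):G]$, which divides $\nu$ by Proposition 4.3. ∎
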